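# Still patches of fractional and many-body waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-zero solution of $(-\Delta)^su+Vu=0$, $0<s\le1$, can neither vanish on a set of positive measure nor vanish to infinite order at a point. Here $V$ is a sum of one-body and pair potentials in $L^{d/2s}_{\rm loc}(\mathbb R^d)$, $d>2s$. The exponent is scale invariant and independent of the number of particles. For $s<1$ it follows that one measurement determines an $L^{d/2s}$ potential in the fractional Calderón problem, including the range $s<1/4$. For $s=1$ we obtain the conjectured unique continuation property of many-body Schrödinger operators in dimension $d\ge3$, and with it the Hohenberg–Kohn theorem in Lieb's class $L^{3/2}+L^\infty$.

## 1. Introduction

Richard Feynman once wondered whether an insect in the corner of a swimming pool could work out, from the ripples that reach it, what goes on in the rest of the pool. Kirkeby [15] showed that for linear water waves it can, and the reason lies below the surface. If the water is still on an open patch, the velocity potential has zero Cauchy data there. It then vanishes at every depth, and hence on the whole surface.

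This argument needs an open patch. In some inverse problems a wave is multiplied by an unknown rough coefficient, and one must rule out that the wave vanishes on a set of positive measure, which may have no interior. This happens in the fractional Calderón problem with one measurement. It also happens in the Hohenberg–Kohn theorem, which says that the ground state density of a system of electrons determines the external potential. So we ask: *can a wave in a rough medium be still on a set of positive measure?*

We show that it cannot, down to the scale-invariant integrability of the potential (Section 4.1, Theorem 4.1). Sections 4.2 and 4.3 apply this to the two inverse problems. The longer proofs are collected in Section 6.

For $s<1$ we use Kirkeby's idea twice. Applied to a magnified limit of the wave, it shows that stillness on the surface implies stillness below it. Applied at the end, it turns a small still ball into a global conclusion. Between these steps lies a Carleman estimate, which we prove by following Taylor coefficients down a vertical line under the surface. In the local case $s=1$ the two Cauchy uniqueness steps drop out, and this estimate carries the proof.

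We now mention earlier work. For one particle and $s=1$, the result is due to Jerison and Kenig [13], together with [3]. For $s<1$, strong unique continuation was proved by Fall and Felli [6] and Rüland [19] under differentiability or pointwise assumptions on the potential. Seo [21] treated continuation from open sets for critical potentials. Ghosh, Rüland, Salo and Uhlmann [8] proved continuation from sets of positive measure for bounded potentials when $s\ge1/4$. They deduced uniqueness from one measurement in that range, and for continuous potentials for all $s$. Harrach and Lin [10] recently obtained a one-measurement result for all $s$ when the potentials are non-negative and ordered. To our knowledge, general bounded potentials with $s<1/4$, and $L^{d/2s}$ potentials, had remained open.

For $N$ particles, applying [13] directly requires potentials in $L^{dN/2}_{\rm loc}$, which eventually excludes the Coulomb potential. Conditions independent of $N$ go back to [20]. The best result we know for interacting particles in $d\ge3$ is Garrigue's [7], which covers exponents above $\max(2,2d/3)$. The case $L^{d/2}$ was raised by Lieb [17] in 1983 and is conjectured in [16].

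## 2. Mathematical model

### 2.1 The forward problem

Fix integers $d,N\ge1$ and $s\in(0,1]$ with $d>2s$. Put
$$n=dN,\qquad p=\frac d{2s},$$
and write $x=(x_1,\dots,x_N)\in(\mathbb R^d)^N$. For a unit vector $a\in\mathbb R^N$, let $a\cdot x=\sum a_ix_i\in\mathbb R^d$.

Let $\mathcal A$ be a finite non-empty set of unit vectors, let $0\le V_a\in L^p_{\rm loc}(\mathbb R^d)$ for $a\in\mathcal A$, and let $\Omega\subset\mathbb R^n$ be open. A *wave* is a function $u$ such that $g=(-\Delta)^su$ is locally integrable in $\Omega$ and
$$|g|\le\sum_{a\in\mathcal A}V_a(a\cdot x)\,|u|\quad\text{a.e. in }\Omega. \tag{2.1}$$
For $s<1$ we assume $u\in H^s(\mathbb R^n)$. For $s=1$ we assume that $u\in H^1_{\rm loc}(\Omega)$ and that $\Omega$ is connected.

The choice $N=1$ gives the fractional Schrödinger equation. The choices $a=e_i$ and $a=(e_i-e_j)/\sqrt2$ give external and pair potentials.

### 2.2 Measurements

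We call $u$ *still at* $x_0\in\Omega$ if one of the following holds:

1. $\|u\|_{L^2(B_r(x_0))}=O(r^K)$ as $r\to0$, for every $K$.
2. $x_0$ is a point of density one of the set $\{u=0\}$.

A wave that vanishes on a subset of $\Omega$ of positive measure is still at some point, by Lebesgue's density theorem.

## 3. Analysis of the model

### 3.1 Preliminaries

We place the point under study at the origin and write $B_r=B_r(0)$. For $s=1$ we multiply $u$ by a cut-off equal to one near the origin, so that always $u\in H^s(\mathbb R^n)$. Set
$$\mathcal W(x)=\sum_a\bigl(1+V_a(a\cdot x)\bigr),\qquad \varepsilon(r)=\sum_a\|1+V_a\|_{L^p(\{|\eta|<r\})}.$$
Then $\varepsilon(r)\to0$ as $r\to0$. The Hölder and Sobolev inequalities in the variable $a\cdot x$, with the orthogonal variables fixed, give
$$\int_{B_r}\mathcal W|f|^2\le C\varepsilon(r)\|f\|_{\dot H^s}^2,\qquad\text{and hence}\qquad \int_{B_r}\mathcal W\le Cr^{n-2s}\quad(r\le1). \tag{3.1}$$
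In particular $\langle g,f\rangle=\int gf$ for all $f\in H^s$ with compact support in $\Omega$.

For $s<1$ we regard $\mathbb R^n$ as the surface of the half-space $\{(x,z):z>0\}$, where $z$ is the depth. We use the measure $d\mu=z^{1-2s}dx\,dz$ and half-balls $B_r^+$. The Caffarelli–Silvestre extension $U$ of $u$ [2] lies locally in $H^1(\mu)$ up to the surface and has trace $u$. For every $\Phi\in H^1(\mu)$ with bounded support,
$$\int\nabla U\cdot\nabla\Phi\,d\mu=c_s\langle g,\Phi|_{z=0}\rangle,\qquad \|\Phi|_{z=0}\|_{\dot H^s}^2\le C\int|\nabla\Phi|^2d\mu. \tag{3.2}$$
A sequence that is locally bounded in $H^1(\mu)$ has a subsequence that converges locally in $L^2(\mu)$, with traces converging in $L^2_{\rm loc}$. For $s=1/2$, $U$ is the velocity potential of deep water.

We need the following form of the fact used in [15]. See [19, Proposition 2.2] and the proof of [9, Theorem 1.2].

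**Cauchy uniqueness.** *Let $U$ be locally in $H^1(\mu)$ up to the surface, and let $\nabla\cdot(z^{1-2s}\nabla U)=0$ for $z>0$. If $U$ and $z^{1-2s}\partial_zU$ vanish on a non-empty open part of the surface, then $U=0$.*

For $s=1$ we let $U=u$, $B_r^+=B_r$ and $d\mu=dx$, and we read traces as the functions themselves. Then (3.2) and the compactness statement remain true.

### 3.2 Stillness and a Carleman estimate

**Lemma 3.1.** *If a wave $u$ is still at the origin, then $\int_{B_r}\mathcal W|u|^2=O(r^K)$ for every $K$.*

Let $\mathcal R(x)=c_{n,s}|x|^{2s-n}$ be the fundamental solution of $(-\Delta)^s$, and let $If=\mathcal R*f$. Suppose that $f$ has compact support and $\int|x|^{-K}|f|<\infty$ for all $K$. Define
$$T_mIf(x)=\sum_{|\gamma|<m}\frac{x^\gamma}{\gamma!}\int(\partial^\gamma\mathcal R)(-y)f(y)\,dy,\qquad K_mf=If-T_mIf.$$
If $f$ vanishes near the origin, $T_mIf$ is the Taylor polynomial of $If$ of degree $m-1$. We also write $T_m\psi$ for this Taylor polynomial of any smooth $\psi$.

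**Proposition 3.2.** *Let $a,b\in\mathbb R^N$ be unit vectors, let $m\ge3$, and put $\beta=m-\frac12+\frac n2-s$. Let $W,W'\in L^{2p}(\mathbb R^d)$. Let $h$ have compact support, with $|x|^{-K}h\in L^2$ for all $K$. Then*
$$\bigl\|W(a\cdot x)|x|^{-\beta}K_m\bigl(W'(b\cdot x)h\bigr)\bigr\|_{L^2}\le C\|W\|_{L^{2p}}\|W'\|_{L^{2p}}\bigl\||x|^{-\beta}h\bigr\|_{L^2},$$
*where $C$ depends only on $d,N,s,a,b$, and not on $m$.*

**Remark 3.3.** For $N=1$ this is a form of the inequality for Riesz potentials of Jerison and Kenig and of Stein's appendix to [13]. What is new is the case $N>1$, where the weights only need the integrability that is critical in $\mathbb R^d$.

The gain comes from writing $|x|^{-2\beta}$ as an average of Gaussians, which factor over the particles. Gaussian weights and the Hermite operator are borrowed from work on the heat equation by Poon [18], Escauriaza [4], Escauriaza and Vega [5], and Jeong, Lee and Ryu [12]. The endpoint summation is that of Keel and Tao [14]. The separate treatment of orthogonal and non-orthogonal pairs $a,b$ follows Iorio and O'Carroll [11].

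## 4. The inverse problem

We consider three problems:

1. Determination of a wave from one point of stillness.
2. Determination of a fractional potential from one measurement.
3. Determination of an external potential from a ground state density.

### 4.1 Problem 1: One point of stillness

**Theorem 4.1.** *Let $u$ be a wave that is still at some point of $\Omega$. If $s<1$, then $u=0$ in $\mathbb R^n$. If $s=1$, then $u=0$ in $\Omega$.*

**Corollary 4.2.** *A non-zero wave is non-zero almost everywhere in $\Omega$.*

**Remark 4.3.** For $s=1$ the exponent in Theorem 4.1 cannot be lowered. The function $u=\exp(-|x|^{-\epsilon})$ on $\mathbb R^d$ has $\Delta u/u=O(|x|^{-2-2\epsilon})$ near the origin, and products of such functions give examples for every $N$.

*Proof of Theorem 4.1.* Let the point be the origin, and let $\overline{B_R}\subset\Omega$ with $R\le1$ to be chosen. By Lemma 3.1 and Cauchy–Schwarz, $\mathcal W|u|^2|x|^{-K}$ and $|g||x|^{-K}$ are integrable on $B_R$ for every $K$.

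Take $\chi\in C_c^\infty(B_R)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{R/2}$. Put $g_0=\chi g$. By (3.1), $g_0\in\dot H^{-s}$. Since $n>2s$, we can write
$$u=Ig_0+\psi,\qquad \psi=I\bigl((1-\chi)g\bigr).$$

*The near part.* Let $W_a=(1+V_a)^{1/2}1_{\{|\eta|<R\}}$, so that $\|W_a\|_{L^{2p}}^2\le\varepsilon(R)$. Then
$$g_0=\sum_bW_b(b\cdot x)h_b,\qquad h_b=\frac{W_b(b\cdot x)g_0}{\mathcal W},$$
and (2.1) gives $\sum_b|h_b|^2\le\mathcal W|u|^21_{B_R}$. We apply Proposition 3.2 to all pairs $a,b\in\mathcal A$ and obtain
$$\|\mathcal W^{1/2}|x|^{-\beta}K_mg_0\|_{L^2(B_R)}\le C_0\,\varepsilon(R)\,\|\mathcal W^{1/2}|x|^{-\beta}u\|_{L^2(B_R)}. \tag{4.1}$$
Fix $R$ with $C_0\varepsilon(R)\le1/2$, and put $r=R/16$.

*The far part.* Near the origin, $\psi(x)=\langle g,(1-\chi)\mathcal R(x-\cdot)\rangle$. The function $(1-\chi)\mathcal R(x-\cdot)$ is a symbol of order $2s-n$, and therefore lies in $\dot H^s$. It is bounded and holomorphic in that space for complex $|x|<R/8$. Cauchy's estimates give $|\psi-T_m\psi|\le C(|x|/r)^m$ on $B_r$, with $C$ independent of $m$.

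Since $2(m-\beta)=1+2s-n$, summing the second bound in (3.1) over dyadic shells yields
$$\|\mathcal W^{1/2}|x|^{-\beta}(\psi-T_m\psi)\|_{L^2(B_r)}\le Cr^{-m}. \tag{4.2}$$

*The Taylor polynomials cancel.* On $B_r$ we have
$$u=K_mg_0+(\psi-T_m\psi)+P_m,\qquad P_m=T_mIg_0+T_m\psi.$$
By (4.1), (4.2) and $\mathcal W\ge1$, we get $|x|^{-\beta}P_m\in L^2(B_r)$. Hence $P_m$ has no terms of degree $\le\beta-n/2$, and in particular none of degree $\le m-2$. But $P_m$ consists of the terms of $P_{m+1}$ of degree $\le m-1$. So $P_m=0$.

*Absorption.* The number $J=\|\mathcal W^{1/2}|x|^{-\beta}u\|_{L^2(B_r)}$ is finite, and
$$J\le\tfrac12J+\tfrac12r^{-\beta}\|\mathcal W^{1/2}u\|_{L^2(B_R)}+Cr^{-m}.$$
Thus $r^\beta J$ stays bounded as $m\to\infty$. This forces $u=0$ on $B_r$.

If $s<1$, then $g=0$ on $B_r$ by (2.1). So $U$ has zero Cauchy data on $B_r$, and $U=0$.

If $s=1$, the radius $r$ can be chosen uniformly for base points in a compact subset of $\Omega$. The largest open subset of $\Omega$ on which $u$ vanishes is therefore relatively closed, and it equals $\Omega$. ∎

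### 4.2 Problem 2: One measurement in the fractional Calderón problem

Here $N=1$. Let $\Omega\subset\mathbb R^d$ be bounded and open, and put $\Omega_e=\mathbb R^d\setminus\overline\Omega$.

**Theorem 4.4.** *Let $0<s<1$, $d>2s$ and $q_1,q_2\in L^{d/2s}(\Omega)$. Let $u_1,u_2\in H^s(\mathbb R^d)$ solve*
$$(-\Delta)^su_j+q_ju_j=0\ \text{ in }\Omega,\qquad u_j=f\ \text{ in }\Omega_e,$$
*with the same $f\ne0$. If $(-\Delta)^su_1=(-\Delta)^su_2$ on a non-empty open subset of $\Omega_e$, then $q_1=q_2$ a.e.*

*Proof.* We argue as in [8]. The extension of $u_1-u_2$ has zero Cauchy data on the open subset, so $u_1=u_2$. Subtracting the equations gives $(q_1-q_2)u_1=0$ in $\Omega$. Since $f\ne0$, Corollary 4.2 shows that $u_1\ne0$ a.e. in $\Omega$. ∎

### 4.3 Problem 3: The Hohenberg–Kohn theorem

Here $s=1$ and $d\ge3$. For real $v,w\in L^{d/2}(\mathbb R^d)+L^\infty(\mathbb R^d)$ with $w$ even, consider
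$$H(v)=\sum_{i=1}^N\bigl(-\Delta_{x_i}+v(x_i)\bigr)+\sum_{i<j}w(x_i-x_j).$$
We regard it as a quadratic form on antisymmetric $H^1$ functions with finitely many spin states. A ground state is a normalized minimizer $\Psi$. Its density is
$$\rho_\Psi(x_1)=N\sum_{\rm spins}\int|\Psi|^2\,dx_2\cdots dx_N.$$

**Theorem 4.5.** *Let $v_1,v_2,w\in L^{d/2}+L^\infty$ be as above. If $H(v_1)$ and $H(v_2)$ have ground states with the same density, then $v_1-v_2$ is constant a.e.*

*Proof.* The reduction to unique continuation is classical [17]. Let $\Psi_j$ be the ground states, $E_j$ their energies and $\rho$ their common density. Then
$$E_2\le\langle\Psi_1,H(v_2)\Psi_1\rangle=E_1+\int(v_2-v_1)\rho,$$
and the same holds with the indices exchanged. Adding the two inequalities shows that both are equalities. So $\Psi_1$ is also a ground state of $H(v_2)$.

The forms commute with permutations of the particles. Hence each spin component $u$ of $\Psi_1$ solves both eigenvalue equations in the sense of distributions, and
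$$\Bigl(\sum_i(v_1-v_2)(x_i)-E_1+E_2\Bigr)u=0\quad\text{a.e.}$$
Choose a component $u\ne0$. It satisfies (2.1) in $\mathbb R^n$, so $u\ne0$ a.e. by Corollary 4.2. Thus $\sum_i(v_1-v_2)(x_i)$ is constant a.e., and Fubini's theorem finishes the proof. ∎

## 5. Conclusion

Scale-invariant integrability of the potential is enough to keep a wave from being still on a set of positive measure. For $s<1$ the insect therefore needs no open patch: stillness at one point, in the sense of Section 2.2, already forces the whole wave to vanish. The same proof gives many-body unique continuation and the Hohenberg–Kohn theorem at the exponent $d/2$.

We have not treated the low-dimensional cases $d\le2s$, magnetic fields, variable leading coefficients, or sums $\sum_i(-\Delta_{x_i})^s$ with $s<1$.

## 6. Proofs

### 6.1 Proof of Lemma 3.1

Rescaling arguments of this kind appear in [6, 8, 19], and for $s=1$ the lemma is close to [3].

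Put $M(r)=\int_{B_r^+}|U|^2d\mu$. Let $\chi$ be a cut-off equal to one on $B_r^+$, supported in $B_{2r}^+$, with $|\nabla\chi|\le C/r$. Testing (3.2) with $\chi^2\overline U$, and using (2.1) and (3.1), gives
$$\int|\nabla(\chi U)|^2d\mu\le Cr^{-2}M(2r)+C\varepsilon(2r)\int|\nabla(\chi U)|^2d\mu.$$
For small $r$ the last term can be absorbed. Using (3.1) and (3.2) once more,
$$\int_{B_r^+}|\nabla U|^2d\mu+\int_{B_r}\mathcal W|u|^2\le Cr^{-2}M(2r). \tag{6.1}$$
It therefore suffices to prove that $M(r)=O(r^K)$ for every $K$.

Suppose not. Then for some $K$ the sequence $2^{jK}M(2^{-j})$ is unbounded. We select indices at which it exceeds $1$ and all its earlier values. This gives radii $r_k\to0$ with
$$M(r_k)\ge r_k^K,\qquad M(2^ir_k)\le2^{iK}M(r_k)\quad\text{whenever } i\ge0,\ 2^ir_k\le1.$$

Let $U_k$ be the multiple of $U(r_k\,\cdot)$ that has norm one in $L^2(B_1^+,\mu)$, and let $u_k$ be its trace. By (6.1), the sequence $U_k$ is bounded in $H^1(B_L^+,\mu)$ for every $L$. A subsequence converges weakly in these spaces and strongly in $L^2(B_L^+,\mu)$. The limit $U_\infty$ has norm one on $B_1^+$, and the traces converge in $L^2_{\rm loc}$.

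The trace of $U_\infty$ vanishes on $B_1$. Indeed, in case 1 of Section 2.2,
$$\|u_k\|_{L^2(B_1)}^2=r_k^{2-2s}M(r_k)^{-1}\|u\|_{L^2(B_{r_k})}^2\to0,$$
and in case 2, $u_k\to0$ in measure on $B_1$. For $s=1$ this is already a contradiction.

For $s<1$, the function $u_k$ satisfies (2.1) with the potentials $r_k^{2s}V_a(r_k\,\cdot)$. Their $L^p$ norms on $\{|\eta|<L\}$ are at most $\varepsilon(Lr_k)$, which tends to zero. By (3.1) and (3.2), it follows that
$$\int\nabla U_\infty\cdot\nabla\Phi\,d\mu=0$$
for all $\Phi\in H^1(\mu)$ with bounded support. So $U_\infty$ is a solution with zero Cauchy data on $B_1$. By Cauchy uniqueness $U_\infty=0$, a contradiction. ∎

### 6.2 Estimates for the Hermite operator

On $L^2(\mathbb R^n)$ define
$$A=-\Delta+\frac{|y|^2}{16}-\frac n4,\qquad G(y)=e^{-|y|^2/8},\qquad h_\gamma=G^{-1}(-\partial)^\gamma G^2.$$
The functions $h_\gamma$ form an orthogonal basis, and $Ah_\gamma=\frac{|\gamma|}2h_\gamma$. In particular, $e^{2\pi iA}$ is the reflection $\mathcal Pf(y)=f(-y)$.

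For $|\delta|\le d/2$, define $\varrho\in[1,\infty]$ by $\delta=d(\frac12-\frac1\varrho)$. Let $X_a^\delta$ be the mixed space with the $L^2$ norm in the variables orthogonal to $a\cdot y$, followed by the $L^\varrho$ norm in $a\cdot y$. Thus $X_a^0=L^2$.

For $\delta\ge0$, multiplication by $W(a\cdot y)$ maps $X_a^\delta\to L^2$ and $L^2\to X_a^{-\delta}$, with norm at most $\|W\|_{L^{d/\delta}}$. Conversely, every $f\in X_a^{-\delta}$ factors as $W(a\cdot y)\tilde f$ with $\|W\|_{L^{d/\delta}}\|\tilde f\|_{L^2}=\|f\|_{X_a^{-\delta}}$: take $W$ to be a suitable power of the inner norm of $f$. Hence
$$\|S\|_{X_b^{-\delta}\to X_a^\delta}=\sup\bigl\{\|W(a\cdot y)\,S\,W'(b\cdot y)\|_{L^2\to L^2}:\ \|W\|_{L^{d/\delta}}=\|W'\|_{L^{d/\delta}}=1\bigr\}. \tag{6.2}$$

**Lemma 6.1.** *If $a\cdot b\ne0$, $0\le\delta\le d/2$ and $0<|\theta|\le\pi$, then*
$$\|e^{i\theta A}\|_{X_b^{-\delta}\to X_a^\delta}\le C|\theta|^{-\delta}.$$

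*Proof.* By Mehler's formula, $e^{i\theta A}=M_\theta\mathcal F_\theta M_\theta$. Here $M_\theta$ is multiplication by a unimodular function, and $\mathcal F_\theta$ is unitary with kernel a constant times $e^{iy\cdot y'/\sigma}$, where $\sigma=4\sin(\theta/2)$. With $D=-i\nabla$, the norm on the right of (6.2) therefore equals that of $W(a\cdot y)W'(\sigma\,b\cdot D)$.

Use the linear coordinates
$$y=\frac{b\otimes\eta}{a\cdot b}+y^\perp,\qquad \eta=a\cdot y,\quad a\cdot y^\perp=0.$$
The operator becomes $W(\eta)W'(\sigma(a\cdot b)D_\eta)$, acting in $\eta$ alone. Since $d/\delta\ge2$, the Hölder and Hausdorff–Young inequalities bound its norm by $C|\sigma\,a\cdot b|^{-\delta}\|W\|_{L^{d/\delta}}\|W'\|_{L^{d/\delta}}$. ∎

**Lemma 6.2.** *Let $a,b$ be any unit vectors, and let $|\kappa(\theta)|\le|\theta|^{s-1}$. Then $S=\int_{-\pi}^\pi\kappa(\theta)e^{i\theta A}d\theta$ maps $X_b^{-s}$ to $X_a^s$, with a bound independent of $\kappa$.*

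*Proof.* We treat the integral over $(0,\pi)$. The other half is the same.

*Case $a\cdot b\ne0$.* For $l\ge0$, let $S_l$ be the integral over $\pi2^{-l-1}<\theta\le\pi2^{-l}$. We claim that
$$\|S_l\|_{X_b^{-\delta_2}\to X_a^{\delta_1}}\le C\,2^{l(\delta_1+\delta_2-2s)/2} \tag{6.3}$$
for all $(\delta_1,\delta_2)$ near $(s,s)$.

For $\delta_1=\delta_2\in[0,d/2]$, this follows by integrating Lemma 6.1. Next fix $0<\delta<\min(1,d/2)$. Lemma 6.1 for the pair $b,b$ gives
$$\|S_lf\|_{L^2}^2\le C\,2^{2l(1-s)}\iint_{[0,\pi2^{-l}]^2}|\theta-\theta'|^{-\delta}d\theta\,d\theta'\,\|f\|_{X_b^{-\delta}}^2\le C\,2^{l(\delta-2s)}\|f\|_{X_b^{-\delta}}^2.$$
This is (6.3) at $(0,\delta)$, and the same argument for the adjoint gives it at $(\delta,0)$. Since $0<s<d/2$, the point $(s,s)$ is interior to the convex hull of these points and the diagonal. Riesz–Thorin interpolation proves the claim.

Let $f\in X_b^{-s}\cap L^2$, and let $\varrho<2$ be the Lebesgue exponent of $X_b^{-s}$. Apply the atomic decomposition [14, Lemma 5.1] to the inner norm of $f$. This gives $f=\sum_{j\in\mathbb Z}f_j$, where the inner norm of $f_j$ is at most $Cc_j2^{-j/\varrho}$ and is supported on a set of measure at most $C2^j$. Moreover,
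$$\|c\|_{\ell^2}\le\|c\|_{\ell^\varrho}\le C\|f\|_{X_b^{-s}},\qquad \|f_j\|_{X_b^{-\delta}}\le Cc_j2^{j(\delta-s)/d}.$$
Decompose $\tilde f\in X_a^{-s}\cap L^2$ in the same way. In (6.3), choose $\delta_1,\delta_2=s\pm\epsilon$ with the favourable signs. Then
$$|\langle S_lf_j,\tilde f_k\rangle|\le Cc_j\tilde c_k\,2^{-\epsilon|l/2+j/d|-\epsilon|l/2+k/d|}.$$
The sum over $l$ is at most $Cc_j\tilde c_k2^{-\epsilon|j-k|/2d}$. By Young's inequality, the sum over $j,k$ is at most $C\|c\|_{\ell^2}\|\tilde c\|_{\ell^2}$.

*Case $a\cdot b=0$.* Write $A=A_a+A_b+A'$, where the three Hermite operators act in $a\cdot y$, in $b\cdot y$ and in the remaining variables. Operators acting in different variables commute, so
$$\bigl|\langle W(a\cdot y)e^{i\theta A}W'(b\cdot y)f,\tilde f\rangle\bigr|\le\|W(a\cdot y)e^{i\theta A_a}f\|_{L^2}\,\|W'(b\cdot y)e^{-i\theta A_b}\tilde f\|_{L^2}.$$
By (6.2) and Cauchy–Schwarz, it suffices to prove
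$$\int_0^\pi\theta^{s-1}\|We^{\pm i\theta A_a}f\|_{L^2}^2\,d\theta\le C\|W\|_{L^{d/s}}^2\|f\|_{L^2}^2.$$
Freezing the other variables reduces this to an estimate on $\mathbb R^d$.

For $s=1$ it follows from Hölder's inequality and the endpoint Strichartz estimate [14, Theorem 1.2]. That theorem says that a unitary group with $L^1\to L^\infty$ decay $|\theta|^{-d/2}$ on a time interval, $d\ge3$, maps $L^2$ to $L^2_\theta L^{2d/(d-2)}$ on that interval. The decay is Lemma 6.1 with $N=1$.

For $s<1$, the $TT^*$ argument and Lemma 6.1 reduce the estimate to the $L^2(0,\infty)$ boundedness of the kernel $(\theta\theta')^{(s-1)/2}|\theta-\theta'|^{-s}$. This follows from Schur's test with the function $\theta^{-1/2}$. ∎

Now put $\Lambda(\zeta)=\Gamma(\zeta)/\Gamma(\zeta+s)$.

**Lemma 6.3.** *The operators $\Lambda(A-\nu):X_b^{-s}\to X_a^s$ are uniformly bounded for complex $\nu$ with $\operatorname{dist}(\nu,\frac12\mathbb Z)\ge\frac18$.*

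*Proof.* Apply Cauchy's theorem to $\xi^{\zeta-1}(1-\xi)^{s-1}$ on the unit disc slit along $[0,1]$. For $\operatorname{Re}\zeta>0$ this gives
$$(e^{2\pi i\zeta}-1)\,\Gamma(s)\Lambda(\zeta)=i\int_0^{2\pi}e^{i\theta\zeta}(1-e^{i\theta})^{s-1}d\theta,$$
and the identity extends to all $\zeta\notin\mathbb Z$ by analytic continuation. With $\omega=e^{-2\pi i\nu}$ we obtain
$$\Lambda(A-\nu)=\frac{i}{\Gamma(s)}\,\frac{\omega\mathcal P+1}{\omega^2-1}\int_0^{2\pi}e^{-i\theta\nu}(1-e^{i\theta})^{s-1}e^{i\theta A}d\theta.$$
Here $|e^{-i\theta\nu}|\le\max(1,|\omega|)$ and $|\omega^2-1|\ge c\max(1,|\omega|)^2$. On $(\pi,2\pi)$ we write $e^{i\theta A}=\mathcal Pe^{i(\theta-2\pi)A}$. Since $\mathcal P$ is an isometry of $X_a^s$, Lemma 6.2 applies to both halves of the integral. ∎

### 6.3 Proof of Proposition 3.2

Put $f=W'(b\cdot x)h$. We first restrict $h$ to the set where $|h|+|W'(b\cdot x)|\le j$ and $|x|\ge1/j$. As $j\to\infty$, the corresponding functions $K_mf$ converge in $L^1_{\rm loc}$. By Fatou's lemma we may therefore assume that $f$ is bounded and has compact support away from the origin. Then $If$ is bounded, and smooth near the origin, so
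$$|K_mf(x)|\le C_{f,m}\min(|x|^m,|x|^{m-1}). \tag{6.4}$$

Let $\alpha=\frac m2-\frac14$ and $t=e^\tau$. Define
$$F(\tau,y)=t^{-\alpha}(K_mf)(\sqrt t\,y)\,G(y),\qquad Z(\tau,y)=t^{s-\alpha}f(\sqrt t\,y)\,G(y).$$
Both functions decay exponentially as $|\tau|\to\infty$, in all the mixed norms above. For $F$ this follows from (6.4). For $Z$ it follows from $\alpha>s$ and the support of $f$. Hats will denote Fourier transforms in $\tau$.

*Step 1: we show that*
$$\hat F(\lambda)=\Lambda(A-\alpha-i\lambda)\hat Z(\lambda). \tag{6.5}$$

For any $\varphi$ of polynomial growth,
$$\int\varphi(\sqrt t\,y)\,G\,h_\gamma\,dy=(4\pi)^{n/2}t^{|\gamma|/2}\,(\partial^\gamma e^{t\Delta}\varphi)(0). \tag{6.6}$$
Thus the Hermite coefficients are the Taylor coefficients of the heat extension at depth $t$ below the origin.

Fix $\gamma$. Let $k(t)$, $c(t)$ and $Q(t)$ be the values of $(\partial^\gamma e^{t\Delta}\varphi)(0)$ for $\varphi=f$, $If$ and $T_mIf$, respectively. The function $k$ vanishes to infinite order at $t=0$ and is $O(t^{-(n+|\gamma|)/2})$ at infinity. Its Mellin transform $\tilde k(\zeta)=\int_0^\infty t^{\zeta-1}k\,dt$ is therefore holomorphic for $\operatorname{Re}\zeta<(n+|\gamma|)/2$.

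Since $I=\Gamma(s)^{-1}\int_0^\infty\sigma^{s-1}e^{\sigma\Delta}d\sigma$, we have
$$c(t)=\frac1{\Gamma(s)}\int_t^\infty(\sigma-t)^{s-1}k(\sigma)\,d\sigma.$$
Fubini's theorem and the beta integral give
$$\int_0^\infty t^{\zeta-1}c\,dt=\Lambda(\zeta)\,\tilde k(\zeta+s),\qquad 0<\operatorname{Re}\zeta<\frac{n+|\gamma|}2-s. \tag{6.7}$$

By (6.6), proving (6.5) amounts to proving
$$\int_0^\infty t^{\zeta-1}(c-Q)\,dt=\Lambda(\zeta)\,\tilde k(\zeta+s)\qquad\text{on the line }\operatorname{Re}\zeta=\frac{|\gamma|}2-\alpha. \tag{6.8}$$
If $|\gamma|\ge m$, then $Q=0$ and this line lies in the strip of (6.7).

If $|\gamma|<m$, then $Q=\sum Q_jt^j$ is a polynomial with $2j\le m-1-|\gamma|$. Also $c-Q=O(t^{(m-|\gamma|)/2})$ by (6.4) and (6.6). The left side of (6.7) equals
$$\int_0^1t^{\zeta-1}(c-Q)\,dt+\int_1^\infty t^{\zeta-1}c\,dt+\sum_j\frac{Q_j}{\zeta+j},$$
and this expression continues it meromorphically to $\operatorname{Re}\zeta>(|\gamma|-m)/2$. The line in (6.8) lies in this region. On it, $\operatorname{Re}\zeta+j\le-\frac14$ for every $j$ that occurs, so the last sum equals $-\int_1^\infty t^{\zeta-1}Q\,dt$. This proves (6.8).

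*Step 2: we show that*
$$\|F\|_{L^2(\mathbb R;X_a^s)}\le C\|Z\|_{L^2(\mathbb R;X_b^{-s})},\qquad C\text{ independent of }m. \tag{6.9}$$

The distance from $\alpha+i\lambda$ to $\frac12\mathbb Z$ is $(\frac1{16}+\lambda^2)^{1/2}$. Lemma 6.3 and Cauchy's estimates therefore give
$$\|\partial_\lambda^j\Lambda(A-\alpha-i\lambda)\|_{X_b^{-s}\to X_a^s}\le C_j(1+|\lambda|)^{-j},$$
uniformly in $m$.

Let $\Pi_j$, $j\ge0$, be smooth Littlewood–Paley projections in $\tau$. Each dyadic piece of the multiplier has a convolution kernel whose operator norm is bounded in $L^1(\mathbb R)$, uniformly in $j$ and $m$. Hence (6.5) gives
$$\|\Pi_jF\|_{L^2X_a^s}\le C\sum_{|i-j|\le1}\|\Pi_iZ\|_{L^2X_b^{-s}}.$$

In mixed Lebesgue spaces with all exponents in $(1,\infty)$, the norm of a function is equivalent to that of its Littlewood–Paley square function [1]. The exponents of $X_a^s$ are at least $2$, and those of $X_b^{-s}$ are at most $2$. So Minkowski's inequality yields
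$$\|F\|_{L^2X_a^s}^2\le C\sum_j\|\Pi_jF\|_{L^2X_a^s}^2,\qquad \sum_j\|\Pi_jZ\|_{L^2X_b^{-s}}^2\le C\|Z\|_{L^2X_b^{-s}}^2.$$
Together these prove (6.9).

*Step 3: we return to the variable $x$.* Put $W_t=t^{s/2}W(\sqrt t\,\cdot)$, and define $W'_t$ in the same way. This scaling preserves the norm of $L^{d/s}=L^{2p}$. Moreover,
$$Z=W'_t(b\cdot y)\;t^{s/2-\alpha}h(\sqrt t\,y)\,G.$$
By (6.9) and Hölder's inequality,
$$\|W_t(a\cdot y)F\|_{L^2_{\tau,y}}\le C\|W\|_{L^{2p}}\|W'\|_{L^{2p}}\,\|t^{s/2-\alpha}h(\sqrt t\,y)G\|_{L^2_{\tau,y}}.$$

Since $\beta=2\alpha+\frac n2-s$, every measurable $\varphi$ satisfies
$$\|t^{s/2-\alpha}\varphi(\sqrt t\,y)G\|_{L^2_{\tau,y}}^2=\int|\varphi(x)|^2\int_0^\infty t^{-\beta}e^{-|x|^2/4t}\,\frac{dt}t\,dx=4^\beta\Gamma(\beta)\,\bigl\||x|^{-\beta}\varphi\bigr\|_{L^2}^2.$$
We use this with $\varphi=W(a\cdot x)K_mf$ on the left and $\varphi=h$ on the right. The factor $4^\beta\Gamma(\beta)$ cancels, and the proposition follows. ∎
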